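\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\oO}{\overline{\cO}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BD}{{\mathbb D}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\tr}{{\bf 1}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wfd}{wd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\title{Cohomology of tilting modules for Frobenius kernels and functions on nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

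\begin{document}
\maketitle

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic $p$ and an almost simple, simply connected group $G$ over $k$, with Lie algebra $\fg$ and Coxeter number $h$. Except in 2.1 we assume that $p>h$. Write $G_1$ for the Frobenius kernel, $\tr$ for the trivial module and $T(\lambda)$ for the indecomposable tilting module of highest weight $\lambda$. By \cite{FP, AJ} the algebra $H^{\bullet}(G_1,\tr)$ is the algebra $k[\cN]$ of functions on the nilpotent cone, with linear functions in degree 2. We identify $G/G_1$ with $G$, so the cohomology of a $G$-module is a graded $G$-equivariant $k[\cN]$-module.

V.~Ostrik \cite{O1} proved that, over the small quantum group, the cohomology of the tilting module $\Theta_{s_a}\tr$ is the algebra of functions on the closure of the subregular orbit. He remarked that the same holds over $G_1$. In the quantum case all orbits are now understood. Confirming conjectures from \cite{O2}, R.~Bezrukavnikov \cite{Be} identified the cohomology of indecomposable tilting modules with that of simple perverse coherent sheaves. Together with the Hinich--Panyushev Theorem \cite{Hi, Pa}, this shows that $\BC[\cO]$ occurs for every nilpotent orbit $\cO$.

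Less is known over $G_1$. P.~Achar, W.~Hardesty and S.~Riche \cite{AHR1} reduced to the quantum case when $p$ exceeds an unknown bound, and type $A$ was treated in \cite{Ha, AH1}. For all $p>h$, Achar and Hardesty \cite{AH2} determined the support of $H^{\bullet}(G_1,T(\lambda))$ and its restriction to the open orbit of the support. Their theorem shows that for each nilpotent orbit $\cO$ there is exactly one indecomposable tilting module $T_{\cO}$ whose cohomology is supported on $\oO$ and restricts to the trivial line bundle on $\cO$. For the subregular orbit it is $\Theta_{s_a}\tr$. We compute the whole cohomology of $T_{\cO}$.

\medskip
{\bf Main Theorem.} {\em Let $p>h$ and let $\cO$ be any nilpotent orbit. Then $H^{odd}(G_1,T_{\cO})=0$, and
$$H^{2\bullet}(G_1,T_{\cO})\cong k[\cO]$$
as graded $G$-equivariant $k[\cN]$-modules. There is a morphism of $G$-modules $T_{\cO}\otimes T_{\cO}\to T_{\cO}$ for which this is an isomorphism of algebras.}
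\medskip

{\bf Remark.} The algebra $k[\cO]$ is the normalization of $k[\oO]$. The Example at the end shows that it cannot be replaced by $k[\oO]$. We prove nothing about cohomology for $p\le h$.

The proof needs a substitute for the Hinich--Panyushev Theorem. Theorem 1 provides it: {\em for every odd very good $p$ and every $\cO$, the ring $k[\cO]$ is Gorenstein and strongly $F$-regular.} The closest earlier results known to us are the Frobenius splittings of \cite{MK} in type $A$ and of \cite{KLT} for cotangent bundles of flag varieties, and the $F$-regularity of the variety of nilpotent matrices \cite{JPS}.

We also settle two conjectures on all tilting modules. A dominant weight $\lambda$ lies in the lower closure of a unique alcove. Let $\cO(\lambda)$ be the orbit attached by Lusztig's bijection to the two-sided cell of this alcove. J.~Humphreys \cite{Hu} conjectured that the support of $\Ext^{\bullet}_{G_1}(T(\lambda),T(\lambda))$ is the closure of $\cO(\lambda)$. Achar and Hardesty \cite{AH1} conjectured that the scheme-theoretic support of $H^{\bullet}(G_1,T(\lambda))$ is reduced. Both were left open for general $G$ and $p>h$, see the introduction of \cite{AH2}. They are proved below in Theorem 2 and the Corollary: {\em for all $p>h$ the annihilator of $\Ext^{\bullet}_{G_1}(T(\lambda),T(\lambda))$ is exactly the prime ideal of $\overline{\cO(\lambda)}$.}

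\section{Proof of the Main Theorem}
Throughout, $R=k[\cO]$, and $R_d$ is its component of polynomial degree $d$. The ring $R$ is finite over $k[\oO]$, and $R_0=k$. We say that an object is {\em built from} some objects if it is an iterated extension of them in the derived category.

\subsection{Frobenius splitting}
In this subsection $p$ is any odd very good prime. Then the orbit maps in $G$ and in $\fg$ are separable, and $\fg$ has a nondegenerate invariant symmetric form $\la\,,\ra$ defined over ${\mathbb F}_p$. Every nilpotent orbit is $G$-isomorphic to a unipotent class. Fix opposite Borel subgroups $B^{\pm}=HU^{\pm}$. For $P\in\fg$ write $P=P_-+P_0+P_+$ accordingly, and put $rP=P_+-P_-$.

Let $\dim\cO=2c$. The $c$-th divided power (the Pfaffian) of the Kirillov--Kostant form is an invariant volume form $\vol$ on $\cO$, of degree $c$ under dilations. Let ${\sf C}$ be the Cartier operator. Define $\Tr:R\to R$ by ${\sf C}(a\,\vol)=\Tr(a)\,\vol$. This map is additive and $G$-equivariant, and $\Tr(a^pb)=a\Tr(b)$. It sends $R_{pd+(p-1)c}$ to $R_d$ and kills the other components.

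\medskip
{\bf Lemma 1.} {\em There is $f\in R$ with $\Tr(f^{p-1})=1$.}

{\bf Proof.} Identify $\cO$ with the class of a unipotent element $u\in B^+$. Put $K=k(G)$. Let $\Lambda\subset\Omega^2_K$ be the additive group generated by the forms $d\log s\wedge d\log t$. For $g,g'\in G(K)$ put
$$b(g,g')=\la g^{-1}dg\wedge dg'\,g'^{-1}\ra\in\Omega^2_K .$$
This is a 2-cocycle, and $b(g,g^{-1})=0$. It defines a central extension $E=G(K)\times\Omega^2_K/\Lambda$ of $G(K)$.

{\em Step 1: the extension splits.} The cocycle vanishes if one argument is in $G(k)$. It also vanishes if both arguments are in $G(k(t))$ for a single $t\in K$. If $B$ is a Borel subgroup containing $H$, then the restriction of $b$ to $B(K)$ depends only on the torus components and takes values in $\Lambda$. So $B(K)\times0$ is a subgroup of $E$.

We check that the elements $\tilde x_{\alpha}(t)=(x_{\alpha}(t),0)$ satisfy Steinberg's presentation of $G(K)$, see \cite{St}, Theorem 8. Additivity and each commutator relation take place in some $B(K)\times0$. The elements $\tilde w_{\alpha}(t)=\tilde x_{\alpha}(t)\tilde x_{-\alpha}(-t^{-1})\tilde x_{\alpha}(t)$ and $\tilde h_{\alpha}(t)=\tilde w_{\alpha}(t)\tilde w_{\alpha}(1)^{-1}$ have second component 0, since they involve only one $t$. Hence $\tilde h_{\alpha}$ is multiplicative. The rank one relation $\tilde w_{\alpha}(t)\tilde x_{\alpha}(s)\tilde w_{\alpha}(t)^{-1}=\tilde x_{-\alpha}(-t^{-2}s)$ holds because $\tilde w_{\alpha}(t)=\tilde h_{\alpha}(t)\tilde w_{\alpha}(1)$ and $w_{\alpha}(1)\in G(k)$. We obtain a map $\phi:G(K)\to\Omega^2_K/\Lambda$ which vanishes on $B^{\pm}(K)$ and on $G(k)$, with
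$$\phi(gg')=\phi(g)+\phi(g')+b(g,g').$$

Let $x\in G(K)$ be the generic point and let $g=xux^{-1}$. The class of $u$ meets the big cell, so $g=vw$ with $v\in B^-(K)$ and $w\in U^+(K)$. The two factorizations of $g$ give $\phi(g)=b(xu,x^{-1})$ and $\phi(g)=b(v,w)$. Therefore
$$\omega:=b(v,w)-b(xu,x^{-1})\in\Lambda .$$

{\em Step 2: the inverse of $\omega$.} Evaluate $\omega$ on the right invariant vector fields $\xi,\xi'\in\fg$. Put $X=\Ad_v^{-1}\xi$, $Y=\Ad_w\xi$ and $P=X-Y$, and define $X',Y',P'$ similarly. We have $dg(\xi)=\xi g-g\xi$, so $v^{-1}dv+dw\,w^{-1}=v^{-1}dg\,w^{-1}$ takes the value $P$ on $\xi$. Using $\la X,X'\ra=\la Y,Y'\ra$ we get
$$\omega(\xi,\xi')=\la P,rP'\ra+\la X,Y'\ra-\la Y,X'\ra=\la P,rP'\ra-\la X+Y,P'\ra=-\la\xi,\zeta\ra,$$
where
$$\zeta=\Ad_v(1-r)P'+\Ad_w^{-1}(1+r)P'.$$
The vector $\zeta$ depends only on $g$ and $dg(\xi')$. By skew symmetry, $\omega$ descends to a 2-form on $\cO\cap B^-B^+$.

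The two summands of $\zeta$ lie in ${\rm Lie}\,B^-$ and ${\rm Lie}\,B^+$, and both have torus component $P'_0$. So they equal $\frac12(1-r)\zeta$ and $\frac12(1+r)\zeta$. It follows that
$$(1-r)\zeta+\Ad_g(1+r)\zeta=4\Ad_vP'=4\,dg(\xi')\,g^{-1}.$$
Thus $\omega$ is nondegenerate. The left side is a regular function of $(g,\zeta)$, so the inverse of $\omega$ extends to a regular map $T^*\cO\to T\cO$. Write the $c$-th divided power as $\omega^{[c]}=\vol/f$. Up to sign, $f^2$ is the determinant of that regular map. Hence $f\in R$.

{\em Step 3.} By Step 1 the pullback of $\omega$ to $G$ is a sum of forms $d\log s_i\wedge d\log t_i$. Its $c$-th divided power is the $c$-th elementary symmetric function of these forms, and so it is fixed by ${\sf C}$. The Cartier operator commutes with pullback. Pullback of forms is injective, because $G\to\cO$ is separable. So ${\sf C}(\vol/f)=\vol/f$. Multiplying by $f$ gives ${\sf C}(f^{p-1}\vol)=\vol$. \qed

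\medskip
{\bf Remark.} The form $\omega$ is known. It is the quasi-Hamiltonian form of \cite{AMM}, corrected so as to give the symplectic form on a leaf of the dual Poisson--Lie group, compare \cite{Boa}. The idea that such forms come from $K_2$ is found in \cite{BD, FG}.

\medskip
{\bf Theorem 1.} {\em For $p$ odd and very good, the ring $k[\cO]$ is strongly $F$-regular and Gorenstein. In particular it is Cohen--Macaulay.}

{\bf Proof.} Let $\fm=R_{>0}$. Following \cite{AE}, consider the ideal
$$J=\{a\in R\ |\ \Tr^e(aR)\subset\fm\ \text{ for all }e\ge0\}.$$
It lies in $\fm$ and is stable under $\Tr$, $G$ and dilations. It is prime. Indeed, suppose that $y=\Tr^e(aa')$ and $z=\Tr^{e'}(bb')$ are not in $\fm$. Then $\Tr^{e+e'}\bigl(aa'(bb'y^{p^{e'}-1})^{p^e}\bigr)=yz$ is not in $\fm$, so $ab\notin J$.

The variety ${\rm Spec}\,R/J$ has a dense $G$-orbit $Y$, which is finite over a nilpotent orbit $\cO'$ of some dimension $2c'$. The map $Y\to\cO'$ is \'etale, since $G\to\cO'$ is separable. So the volume form of $\cO'$ defines an operator $\Tr_Y$ on functions on $Y$. The operator induced by $\Tr$ on $R/J$ is nonzero by Lemma 1. As $Y$ is smooth, it has the form $\Tr_Y(a\,\cdot)$ with $a\in k[Y]$. By $G$-equivariance $a$ is a nonzero constant. Comparing degrees gives $c'=c$, that is, $J=0$.

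This says that $R_{\fm}$ is strongly $F$-regular. Since $R$ is graded, $R$ is strongly $F$-regular, and hence Cohen--Macaulay \cite{HH}. The complement of $\cO$ in ${\rm Spec}\,R$ has codimension at least 2, so $\vol$ generates the canonical module. \qed

\subsection{Silting complexes}
From now on $p>h$. Let $D$ be the bounded derived category of $G\times\Gm$-equivariant coherent sheaves on $\cN$, where linear functions have weight 2. Put $(M\la n\ra)_j=M_{n+j}$ and $\{n\}=[n]\la-n\ra$. Give $H^i(E)_j$ the {\em total degree} $i+j$. The shift $\{1\}$ preserves it.

For a nilpotent orbit $\cC$ put $\cN_{\cC}=\cN\setminus(\overline{\cC}\setminus\cC)$. Choose $e\in\cC$ and an associated cocharacter $\varphi$, see \cite{J2}. Let $Z$ be the common centralizer of $e$ and $\varphi$. It is reductive, and the order of $Z/Z^{\circ}$ is prime to $p$. The stabilizer of $e$ in $G\times\Gm$ is an extension of $Z\times\Gm$ by a unipotent group. Thus a $Z$-module $M$ defines a vector bundle $\underline M$ on $\cC$, on whose fibre $\Gm$ acts trivially. We regard $\underline M$ as a sheaf on $\cN_{\cC}$. We use the following results of \cite{AH2}.

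(a) For each orbit $\cC$ and each indecomposable tilting $Z$-module $\tau$ there is an indecomposable object $S(\cC,\tau)\in D$, supported on $\overline{\cC}$, which restricts to $\underline\tau$ on $\cN_{\cC}$. The direct sums of the objects $S(\cC,\tau)\{n\}$ form a silting subcategory $\cS$. That is, $\cS$ generates $D$, and $\Hom(S,S'[i])=0$ for $S,S'\in\cS$ and $i>0$.

(b) The weights $\lambda$ with $H^{\bullet}(G_1,T(\lambda))\ne0$ are in bijection with the pairs $(\cC,\tau)$. Under this bijection $\cC=\cO(\lambda)$, and $H^{\bullet}(G_1,T(\lambda))\cong H^{\bullet}(S(\cC,\tau))$ as equivariant $k[\cN]$-modules, the right side being graded by total degree. The module $T_{\cO}$ corresponds to $(\cO,\tr)$.

(c) The duality $\BD=R{\mathcal H}om(-,k[\cN])$ takes $\underline\tau$ to $\underline{\tau^*}\{-\codim\cC\}$ on $\cN_{\cC}$.

A silting subcategory is the coheart of a co-$t$-structure, see \cite{AI}. In particular, an object $E$ lies in $\cS$ as soon as $\Hom(E,S[i])=0=\Hom(S,E[i])$ for all $S\in\cS$ and $i>0$. The next lemma is a standard property of co-$t$-structures, compare \cite{Bon}, 8.1.

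\medskip
{\bf Lemma 2.} {\em Let $U\subset\cN$ be open and $G$-stable, with complement $Y$, and let $S,S'\in\cS$. The map $\Hom(S,S'[i])\to\Hom_U(S,S'[i])$ is surjective for $i\ge0$. A morphism $S\to S'$ which vanishes on $U$ factors through an object of $\cS$ supported on $Y$.}

{\bf Proof.} Let $D_Y\subset D$ and $\cS_Y\subset\cS$ consist of the objects supported on $Y$. The derived category of $U$ is $D/D_Y$. By (a) and induction on the number of orbits in $Y$, the category $\cS_Y$ generates $D_Y$. So each $K\in D_Y$ fits in a triangle $K'\to K\to K''$, where $K'$ is built from $\cS_Y[j]$ with $j\le0$, and $K''$ from $\cS_Y[j]$ with $j>0$. Any morphism $S\to K$ factors through $K'$.

Represent a morphism on $U$ by a diagram $S\to X\leftarrow S'[i]$ in which the second arrow has cone $K\in D_Y$. Since $\Hom(K',S'[i+1])=0$, the map $K'\to K$ lifts to $X$. Subtract from $S\to X$ the composite $S\to K'\to X$, which is zero on $U$. The difference lifts to $S'[i]$.

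A morphism $S\to S'$ vanishing on $U$ factors through some $K\in D_Y$, hence through $K'$. There is a triangle $K'''\to K'\to S''$ with $S''\in\cS_Y$ and $K'''$ built from $\cS_Y[j]$ with $j<0$. As $\Hom(K''',S')=0$, the morphism factors through $S''$. \qed

\subsection{Weyl filtration dimension}
Let $M$ be a bounded complex of finite dimensional modules over a reductive group whose component group has order prime to $p$. Let $\wfd M$ be the least $m$ such that $M$ is quasi-isomorphic to a bounded complex of tilting modules in degrees $\ge-m$. Equivalently, $\Hom(M,\tau[i])=0$ for all $i>m$ and all tilting $\tau$. We have $\wfd(M\otimes M')\le\wfd M+\wfd M'$ and $\wfd M[1]=\wfd M+1$. The condition $\wfd\le m$ is stable under extensions. It can be checked on the identity component, and it is not affected by central isogenies or central tori.

For a connected group, $L(\mu)$ is built from the Weyl module $V(\mu)$, which has $\wfd\le0$, and from $({\rm rad}\,V(\mu))[1]$. By strong linkage, $\wfd L(\mu)$ is therefore at most the maximal length of a strictly decreasing $\uparrow$-chain of dominant weights starting at $\mu$. The number of walls separating a weight from the fundamental alcove drops at each step, see \cite{J1}, II.6.6. This gives the bound of \cite{FP}:
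\begin{equation}\label{len}
\wfd L(\mu)\le\ell(\mu):=\sum_{\alpha>0}\Bigl\lfloor\frac{\la\mu+\rho,\alpha^{\vee}\ra-1}{p}\Bigr\rfloor .
\end{equation}
Suppose that the root system is irreducible, and let $\alpha_s$ be a short root. Then $|\mu+\rho|^2$ drops at each step by a positive multiple of $p|\alpha_s|^2$. Hence
\begin{equation}\label{cas}
\wfd L(\mu)\le\frac{|\mu+\rho|^2-|\rho|^2}{p\,|\alpha_s|^2}.
\end{equation}

\medskip
{\bf Lemma 3.} {\em Consider one of the groups $GL(W)$, $Sp(W)$, $SO(W)$, where $n=\dim W<2p$. For a dominant weight $\mu$, written in the standard coordinates, $\wfd L(\mu)\le\|\mu\|:=\sum|\mu_i|$.}

{\bf Proof.} The method is that of Littlewood complexes, compare \cite{SSW}. The modules $\Lambda^iW^*$ are tilting, since $\min(i,n-i)<p$. By the Koszul complex, $S^aW^*$ is built from the $(S^{a-i}W^*\otimes\Lambda^iW^*)[i-1]$ with $i\ge1$. So $\wfd S^aW^*\le a$.

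Let $F_r(W)$ be the variety of flags $W_1\subset\dots\subset W_r\subset W$ with $\dim W_i=i$. Put ${\mathcal L}_{\lambda}=\bigotimes(W_i/W_{i-1})^{-\lambda_i}$. We claim that
\begin{equation}\label{flag}
\wfd R\Gamma(F_r(W),{\mathcal L}_{\lambda})\le\textstyle\sum\lambda_i\qquad\text{if }\lambda_i\ge i-n\text{ for all }i.
\end{equation}
Use induction on $r$, and then on $\lambda_r$. Push forward to $F_{r-1}(W)$. If $\lambda_r<0$ we get zero. Otherwise the last factor of ${\mathcal L}_{\lambda}$ gives the subbundle $S^{\lambda_r}(W/W_{r-1})^*$ of $S^{\lambda_r}W^*$. The quotient is filtered by the bundles $S^{\lambda_r-j}(W/W_{r-1})^*\otimes S^jW_{r-1}^*$ with $j\ge1$. So our complex is built from
$$S^{\lambda_r}W^*\otimes R\Gamma(F_{r-1}(W),{\mathcal L}_{(\lambda_1,\dots,\lambda_{r-1})})\quad\text{and}\quad R\Gamma(F_r(W),{\mathcal L}_{\lambda'})[-1],$$
where $0\le\lambda'_r<\lambda_r$, $\lambda'_i\ge\lambda_i$ for $i<r$, and $\sum\lambda'_i=\sum\lambda_i$. This proves (\ref{flag}).

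For $Sp$ and $SO$ let $\mu$ have $r$ nonzero coordinates, and let $\mu^+$ be the list of their absolute values. The isotropic flags in $F_r(W)$ are the zeros of a regular section of ${\mathcal E}^*$, where ${\mathcal E}=\Lambda^2W_r$ or $S^2W_r$. By Kempf's Theorem, $H^0(\mu)$ is a direct summand of the complex $R\Gamma({\mathcal L}_{\mu^+})$ taken on this zero locus. That complex is built from the $R\Gamma(F_r(W),{\mathcal L}_{\mu^+}\otimes\Lambda^j{\mathcal E})[j]$. The bundle ${\mathcal L}_{\mu^+}\otimes\Lambda^j{\mathcal E}$ is filtered by ${\mathcal L}_{\lambda}$ with $\sum\lambda_i=\|\mu\|-2j$ and $\lambda_i\ge1-(r+1)\ge i-n$. So (\ref{flag}) gives $\wfd H^0(\mu)\le\|\mu\|$.

For $GL$ let $\mu$ have $r$ positive and $s$ negative coordinates. Argue in the same way on $F_r(W)\times F_s(W^*)$, with ${\mathcal E}$ the exterior product of the tautological bundles of ranks $r$ and $s$. Here $r+s\le n$, which gives the required inequalities on both factors.

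Finally, $L(\mu)$ is built from $H^0(\mu)$ and objects $L(\nu)[-1]$ with $\nu<\mu$ and $\|\nu\|\le\|\mu\|$. The Lemma follows by induction. \qed

\medskip
{\bf Lemma 4.} {\em Let $\mu$ be a dominant weight lying in $d$ times the convex hull of the roots. Then $\wfd L(\mu)\le2d$ in the following cases: type $E_7$ with $p\ge31$; type $F_4$ with $p\ge17$; and, if $d$ is an integer, type $G_2$ with $p\ge7$ and type $F_4$ with $p=13$.}

{\bf Proof.} In type $E_7$ the bounds (\ref{cas}) and (\ref{len}) are at most $d(d+17)/p$ and $(34d+336)/p$. For $p\ge31$ the first suffices if $d\le45$, and the second if $d\ge12$. In type $F_4$ they are at most $2d(d+8)/p$ and $(22d+86)/p$. For $p\ge17$ the first suffices if $d\le9$, and the second if $d\ge8$. In type $G_2$ we have $\ell(\mu)\le\lfloor(10d+10)/7\rfloor\le2d$ for $d\ge1$, and $d=0$ is trivial.

There remains $F_4$ with $p=13$. For $d\le6$ we have $\lfloor2d(d+8)/13\rfloor\le2d$. Let $d\ge7$, and write $\mu+\rho=(x_1,x_2,x_3,x_4)$ in the usual coordinates. The positive coroots take the values $x_i\pm x_j$ $(i<j)$, $2x_i$ and $x_1\pm x_2\pm x_3\pm x_4$. These are positive integers, and $2x_1\le2d+11$. Put $[t]=\lfloor(t-1)/13\rfloor$, so that $[s]+[t]\le[s+t-1]$.

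The values involving $x_1$ are $2x_1$ and seven pairs with sum $2x_1$. The other nine values contribute to $\ell(\mu)$ at most $3[2x_2]+2[2x_3]+[2x_4]$. Since $x_2+x_3+x_4\le x_1-1$, we get
$$\ell(\mu)\le[2d+11]+7[2d+10]+3[2d+7].$$
For $d=7,8,\dots,23$ the right side equals
$$11,\ 12,\ 19,\ 22,\ 22,\ 22,\ 22,\ 22,\ 30,\ 30,\ 33,\ 33,\ 33,\ 33,\ 34,\ 41,\ 44,$$
and it grows by 22 when $d$ grows by 13. So it is at most $2d$ unless $d=9$ or $10$. If $d=9$, then $x_1-x_2\le12$ and $x_1+x_2\le26$. This pair contributes at most 1, so $\ell(\mu)\le18$. If $d=10$, then $2x_2\le25$ and $2x_3\le13$. The nine values contribute at most 3, so $\ell(\mu)\le19$. \qed

\medskip
{\bf Lemma 5.} {\em Let $\cC\subset\oO$ be an orbit with ideal sheaf $I$ on $\cN_{\cC}$, and regard $R$ as a sheaf on $\cN_{\cC}$. For every $n$ there is an equivariant coherent subsheaf $R'\subset I^nR$ such that $R/R'$ has a finite filtration whose quotients are of the form $\underline M\la-m\ra$ with $\wfd M\le m$.}

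{\bf Proof.} Let $\fg=\bigoplus\fg_j$ be the grading defined by $\varphi$, and let $H_Z$ be a maximal torus of $Z$. Choose a graded $H_Z$-stable complement $\mathfrak s$ to $[\fg,e]$, and put $\Sigma=e+\mathfrak s$. The algebra $k[\Sigma]$ is polynomial. Its generators have $\Gm\times H_Z$-weights $(j+2,\beta)$, where $j\ge0$ and $\beta$ is a weight of the centralizer $\fg^e_j$ of $e$ in $\fg_j$.

The map $G\times\Sigma\to\fg$ is smooth, and $\Sigma$ meets $\cC$ transversally in the single point $e$. Hence $A=R\otimes_{k[\fg]}k[\Sigma]$ is reduced, and the fibres at $e$ of the bundles $I^iR/I^{i+1}R$ are subquotients of $A$. A nonzero element of $A$ of weight $(m,\mu)$ satisfies a homogeneous monic equation over $k[\Sigma]$. It is not nilpotent, so a positive multiple of $(m,\mu)$ is a weight of $k[\Sigma]$. Thus
\begin{equation}\label{cone}
(m,\mu)\ \text{is a nonnegative rational combination of the weights }(j+2,\beta).
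\end{equation}
In Cases 1--3 we take $R'=I^nR$ and filter by composition factors. It is then enough to show that (\ref{cone}) implies $\wfd L(\mu)\le m$ for the group $Z^{\circ}$.

{\em Case 1: $G$ is classical.} Up to isogeny and central tori, $Z^{\circ}$ is a product of groups $GL(W_i)$, $Sp(W_i)$, $SO(W_i)$, where the $W_i$ are the multiplicity spaces of the Jordan blocks of $e$. We have $\dim W_i\le h+2<2p$. Every weight $\beta$ of $\fg$ has $\|\beta\|\le2$, so $\|\mu\|\le m$. Apply Lemma 3 to each factor.

{\em Case 2: $G$ is exceptional and $e\ne0$.} The root system of $Z^{\circ}$ and the weights of $\fg^e_j$ are the same as over $\BC$, see \cite{Pr, LT}. Let $h_Z$ be the largest Coxeter number of a simple factor of $Z^{\circ}$. (If $Z^{\circ}$ is a torus, there is nothing to prove.) For $j=0$ we have $\la\beta,2\rho_Z^{\vee}\ra\le2(h_Z-1)$. Over $\BC$ the cocharacter $\varphi+2\rho_Z^{\vee}$ comes from a homomorphism $SL_2\to G$. So $j+\la\beta,2\rho_Z^{\vee}\ra\le2(h-1)$ for all $j$. Therefore (\ref{cone}) gives
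$$\la\mu,2\rho_Z^{\vee}\ra\le m\cdot\max\bigl(h_Z-1,\ (2h-3)/3\bigr).$$
The coroots of $Z$ have height at most $h_Z-1$, so (\ref{len}) gives
$$\wfd L(\mu)\le\la\mu,2\rho_Z^{\vee}\ra/(p-h_Z+2).$$
Since $p\ge h+1$, we are done if $h_Z\le\min(h/2+2,\ h/3+4)$. For $G_2,F_4,E_6,E_7,E_8$ this minimum is $5,8,8,10,14$.

By the tables of centralizers \cite{LT} there are two exceptions. The first is the class $(3A_1)''$ in $E_7$. There $Z^{\circ}$ has type $F_4$, and every nonzero $\beta$ is a root of $Z$. The second is the class $A_1$ in $E_8$. There $Z$ has type $E_7$, and the only nonzero $\beta$ which are not roots are the conjugates of $\omega_7$, with $j=1$. They lie in $3/2$ times the convex hull of the roots. In both cases Lemma 4 applies with $d=m/2$.

{\em Case 3: $G$ has type $G_2$ or $F_4$, and $e=0$.} Here $m=2d$ with $d$ an integer, and Lemma 4 applies.

{\em Case 4: $G$ has type $E$, and $e=0$.} We take $R'=R_{\ge N}$ with $N$ large, and show that $\wfd R_d\le2d$. Let $y_i$ be a basis of $\fg^*$ consisting of vectors of weights $\beta_i$. Let $\mathcal T$ be the convex set of all pairs $(\sum t_i,\sum t_i\beta_i)$ with $0\le t_i\le1$.

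We claim that every pair $(d,\mu)$, with $\mu$ a weight of $\Tor^{k[\fg]}_{\bullet}(R,k)_d$, lies in $\mathcal T$. Let $f_0$ be the component of $f^{p-1}$ of weight 0 and degree $(p-1)c$. By Lemma 1, $\Tr(f_0\,\cdot)$ is a homogeneous Frobenius splitting of $R$. So for each power $q$ of $p$, the Frobenius map from the Koszul homology of $R$ for $(y_i)$ to that for $(y_i^q)$ is injective. Thus $q(d,\mu)$ occurs in $\Tor^{k[\fg]}_{\bullet}(R,k[\fg]/(y_i^q))$. Filtering by monomials, we see that $q(d,\mu)$ lies in the sum of $q\mathcal T$ and a fixed finite set. Letting $q\to\infty$ proves the claim.

Normalize $|\alpha|^2=2$. By Kostant's Theorem \cite{Ko}, every weight $\mu$ of $\Lambda^d\fg$ satisfies $|\mu+\rho|^2-|\rho|^2\le2hd$. By convexity this inequality holds on all of $\mathcal T$. So (\ref{cas}) gives
$$\wfd\Lambda^d\fg^*\le d,\qquad\wfd\Tor_j^{k[\fg]}(R,k)_d\le d.$$
Let $K_d=(\dots\to\fg^*\otimes R_{d-1}\to R_d)$ be the Koszul complex. It lives in degrees $-d,\dots,0$, so $\wfd K_d\le2d$. The module $R_d$ is built from $K_d$ and the objects $(\Lambda^i\fg^*\otimes R_{d-i})[i-1]$ with $i\ge1$. By induction on $d$ these have $\wfd\le i+2(d-i)+i-1<2d$. \qed

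\medskip
{\bf Lemma 6.} {\em Up to a shift $\{n\}$, the object $S(\cO,\tr)$ is isomorphic to $R$.}

{\bf Proof.} Call $E\in D$ {\em good} if $\Hom_{\cN_{\cC}}(\underline\tau\{n\},E[i])=0$ for all $\cC$, $\tau$, $n$ and all $i>0$. By Lemma 2 every $S\in\cS$ is good. By Lemma 2 and (c), so is $\BD S$.

We show that $\Hom_U(R,E[i])=0$ for good $E$, $i>0$ and $U$ open and $G$-stable. Use induction on the number of orbits in $U$, and let $\cC$ be an orbit closed in $U$. A morphism $R\to E[i]$ on $U$ vanishes on $U\setminus\cC$ by induction. So it factors through a complex supported on $\cC$. By the Artin--Rees Lemma it vanishes on $I^nR$ for large $n$. Hence it factors through the sheaf $R/R'$ of Lemma 5. (If $\cC\not\subset\oO$, it is already zero.) If $\wfd M\le m$, then $\underline M\la-m\ra$ is built from objects
$$\underline\tau\la-m\ra[j]=\underline\tau\{m\}[j-m],\qquad j\le m.$$
These have no nonzero morphisms to $E[i]$, so our morphism is zero.

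By Theorem 1, $\BD R$ is a shift of a Cohen--Macaulay module with support $\oO$. Such a module is determined by its restriction to $\cO$. So (c) gives $\BD R\cong R\{-\codim\cO\}$. For $S\in\cS$ and $i>0$ we now have
$$\Hom(R,S[i])=0,\qquad\Hom(S,R[i])=\Hom(\BD R,\BD S[i])=0.$$
Thus $R\in\cS$. It is indecomposable, and it restricts to $\underline\tr$ on $\cN_{\cO}$. \qed

\subsection{Support varieties}
For a bounded complex $K$ of finite dimensional $G$-modules let $\cV(K)\subset\cN$ be the support of $\Ext^{\bullet}_{G_1}(K,K)$. It contains the support of $\Ext^{\bullet}_{G_1}(M,K)$ for every $M$. The complex $K$ is quasi-isomorphic to a unique {\em minimal} bounded complex of tilting modules. Minimal means that no component of the differential between indecomposable summands is invertible. Minimal complexes were used to study tensor ideals for quantum groups by J.~Gruber \cite{Gr}.

We will use the following observation. Let $T$ be a tilting module, and suppose that some automorphism of $T$, viewed as a morphism $\tr\to T^*\otimes T$, factors through a module $M$. Then the image of $H^{\bullet}(G_1,M)$ in $\Ext^{\bullet}_{G_1}(T,T)$ contains a unit. Hence
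\begin{equation}\label{unit}
\cV(T)\subset\supp H^{\bullet}(G_1,M).
\end{equation}

\medskip
{\bf Lemma 7.} {\em Let $K$ be a minimal complex of tilting modules. Then for all $i$ we have $\supp H^{\bullet}(G_1,K^i)\subset\supp H^{\bullet}(G_1,K)$ and $\cV(K^i)\subset\cV(K)$.}

{\bf Proof.} Suppose that the first inclusion fails. Then there is an orbit $\cC$ which is open in $Y=\bigcup_i\supp H^{\bullet}(G_1,K^i)$ and does not meet $\supp H^{\bullet}(G_1,K)$. Restrict the spectral sequence
$$E_1^{i,\bullet}=H^{\bullet}(G_1,K^i)\Rightarrow H^{\bullet}(G_1,K)$$
to the complement of $Y\setminus\cC$. By (a) and (b), $E_1^{i,\bullet}$ becomes a bundle $\underline{\tau}^i$, where $\tau^i$ is a tilting $Z$-module. The differential $d_r$ changes the $\Gm$-weight by $1-r$, so it vanishes for $r\ge2$. Thus $\tau^{\bullet}$ is a bounded exact complex of tilting modules, and so it is contractible.

But $\tau^{\bullet}$ is minimal. Indeed, by (b) nonisomorphic indecomposable summands of $K$ which contribute to $\tau^{\bullet}$ give nonisomorphic indecomposable $Z$-modules, and a nilpotent endomorphism induces a nilpotent endomorphism. So $\tau^{\bullet}=0$, a contradiction.

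For the second inclusion we may assume that the top term of $K$ is $K^0$. Let $T$ be an indecomposable summand of $K^0$. Let $M$ be the minimal complex of $T^*\otimes K$. It lives in degrees $\le0$, and $\supp H^{\bullet}(G_1,M^0)\subset\cV(K)$ by the first inclusion. The inclusion $T\to K$ defines a chain map $\tr\to T^*\otimes K$, which up to homotopy factors through $M^0$. So the composite $\tr\to M^0\to T^*\otimes K^0$ corresponds to a map $T\to K^0$ which differs from the inclusion by a map factoring through the differential. By minimality, its projection to $T$ is an automorphism. Now (\ref{unit}) gives $\cV(T)\subset\cV(K)$. Thus $\cV(K^0)\subset\cV(K)$, and so $\cV(K/K^0)\subset\cV(K)$. We conclude by induction on the length of $K$. \qed

\medskip
{\bf Theorem 2.} {\em For $p>h$ and every dominant weight $\lambda$ we have $\cV(T(\lambda))=\overline{\cO(\lambda)}$.}

{\bf Proof.} Both sides depend only on the alcove whose lower closure contains $\lambda$, see \cite{AHR2}, 3.2. So we may assume that $\lambda=w\cdot0$ with $w$ in the affine Weyl group. Put $T=T(\lambda)$. The inclusion $\cV(T)\supset\overline{\cO(\lambda)}$ is \cite{AHR1}, Theorem 1.1.

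The variety $\cV(T)$ is irreducible. To see this, decompose $T^*\otimes T=\bigoplus T_i$ into indecomposable modules, and write ${\rm id}=\sum\epsilon_i$ accordingly. The ring ${\rm End}_G(T)$ is local, so some $\epsilon_i$ is invertible. By (\ref{unit}), $\cV(T)=\supp H^{\bullet}(G_1,T_i)$, and this is an orbit closure by (b). So it remains to prove that $\dim\cV(T)\le n:=\dim\cO(\lambda)$.

Let $s:T^*(G/B)\to\cN$ be the Springer resolution, and let $L_{\nu}$ be the standard line bundles on $T^*(G/B)$. We use the following results.

(d) By \cite{AR} there is a triangulated functor $\Phi$ from the bounded derived category of $G\times\Gm$-equivariant coherent sheaves on $T^*(G/B)$ to the derived category of $G$-modules. It satisfies $\Phi(E\{1\})\cong\Phi(E)$ and
$$\textstyle\bigoplus_j\Hom(E,E'\{j\})\cong\Hom(\Phi E,\Phi E').$$
It takes tensor product with a module $V$ to tensor product with the Frobenius twist of $V$, and $\Phi(L_{\nu})=R{\rm Ind}_B^G(p\nu)$.

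(e) By \cite{ABG} there is a functor $\Phi_q$ with the same properties over $\BC$, for the adjoint group and the quantum group at a $p$-th root of unity. By \cite{Be} the quantum tilting module $T_q(\lambda)$ equals $\Phi_q(E)$ for some $E$. Its support variety is the closure of the complex orbit $\cO(\lambda)$, see \cite{Be} and \cite{AHR1}, 8.4.

Apply (d) with $E'=E\otimes k[G]$. It gives
$$\Ext^q_{G_1}(\Phi E,\Phi E)\cong\textstyle\bigoplus_{i+j=q}\Ext^i_{T^*(G/B)}(E,E)_j,$$
where the groups on the right are nonequivariant. Comparing rates of growth, we get $\dim\cV(\Phi E)=\dim s(\supp E)$. The same holds for $\Phi_q$.

So the object $E$ in (e) is supported over orbits of dimension $\le n$. Its cohomology sheaves are defined over the fraction field of a discrete valuation ring with residue field $\overline{\mathbb F}_p$. Extend each of them to a flat equivariant coherent sheaf over this ring, and pass to $k$. The flat closure of a closed cone in $\fg$ has special fibre of the same dimension. So the sum $\bar E$ of these reductions, placed in the original degrees, satisfies $\dim s(\supp\bar E)\le n$.

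The classes of the $L_{\nu}\{j\}$ span both Grothendieck groups, and they correspond under specialization. Hence $K=\Phi(\bar E)$ has the same character as $T_q(\lambda)$. The highest weight of this character is $\lambda$, with multiplicity 1. So $T(\lambda)$ occurs in the minimal complex of $K$. By Lemma 7, $\dim\cV(T)\le\dim\cV(K)\le n$. \qed

\medskip
{\bf Proof of the Main Theorem.} Put $T=T_{\cO}$. By (b) and Lemma 6, $H^{\bullet}(G_1,T)\cong R$, where $R_d$ has total degree $2d$. This proves everything except the statement about the product.

In particular $\Hom_G(\tr,T)$ is spanned by one element $\eta$, which corresponds to $1\in R$. Write $T^*\otimes T=\bigoplus T_i$ and ${\rm id}=\sum\epsilon_i$ as above. For some $i$ the vector $\epsilon_i\eta$ is a nonzero multiple of $\eta$. This $\epsilon_i$ is not nilpotent, so it is invertible.

By Theorem 2 the cohomology of $T_i$ is supported on $\oO$. So its fibre $\tau$ at a point of $\cO$ is zero or an indecomposable tilting module. Consider the maps $\tr\to T_i\to T$ given by $\epsilon_i$ and by evaluation at $\eta$. On fibres they induce maps $\tr\to\tau\to\tr$ with nonzero composite. Hence $\tau=\tr$, and $T_i\cong T$ by (b). We choose this isomorphism so that $\epsilon_i$ corresponds to $\eta$. Evaluation $T_i\otimes T\to T$, followed by $\epsilon_i^{-1}$, is then a morphism $T\otimes T\to T$ for which $\eta$ is a left unit.

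The induced product $*$ on $R$ is $k[\cN]$-bilinear, and $1*1=1$. For $a,b\in R$ choose a nonzero $z\in k[\oO]$ with $za,zb\in k[\oO]$. Then $z^2(a*b)=(za)*(zb)=z^2ab$. So $*$ is the usual product. \qed

\medskip
{\bf Corollary.} {\em Let $p>h$ and let $\lambda$ be dominant. The annihilator of $\Ext^{\bullet}_{G_1}(T(\lambda),T(\lambda))$ in $k[\cN]$ is the prime ideal of $\overline{\cO(\lambda)}$. The same holds for $H^{\bullet}(G_1,T(\lambda))$ whenever it is nonzero.}

{\bf Proof.} Let $Y\subset\cN$ be closed and $G$-stable, with radical ideal $I_Y$. Let $S\in\cS$ be supported on $Y$. We claim that $I_Y$ kills the image of $1$ in $H^{\bullet}(S)$ under any morphism $\gamma:k[\cN]\to S$. Note that $k[\cN]\in\cS$ by Lemma 6 for the regular orbit.

Use induction on $Y$. We may assume that $S=S(\cC,\tau)\{n\}$. On $\cN_{\cC}$, adjunction shows that $\gamma$ factors through the restriction of functions to $\cC$. By Lemmas 6 and 2, the resulting morphism extends to a morphism $k[\cC]\to S$ in $D$. So $\gamma=\gamma'+\gamma''$, where $\gamma'$ factors through $k[\cC]$ and $\gamma''$ vanishes on $\cN_{\cC}$. The ideal $I_Y$ kills $k[\cC]$. By Lemma 2, $\gamma''$ factors through an object of $\cS$ supported on $\overline{\cC}\setminus\cC$, and induction applies to it. The claim follows.

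Now take $T=T(\lambda)$ and $Y=\overline{\cO(\lambda)}$. By (b) and Theorem 2, $\Ext^{\bullet}_{G_1}(T,T)=H^{\bullet}(S)$ for some $S\in\cS$ supported on $Y$. This cohomology has no negative total degrees. So the complex of $G$-modules $S_{-n}$ lives in degrees $\ge n$, and
$$\Hom(k[\cN],S\{n\})=H^n(S)_{-n}^G .$$
The identity of $T$ is $G$-invariant and has total degree 0. Hence it is a sum of elements to which the claim applies, and $I_Y$ kills it. So $I_Y$ kills $\Ext^{\bullet}_{G_1}(T,T)$, and also the module $H^{\bullet}(G_1,T)$ over this algebra. The annihilators are no larger, since the supports equal $Y$ by Theorem 2 and (b). \qed

\medskip
{\bf Example.} In the subregular case the map $H^{\bullet}(G_1,\tr)\to H^{\bullet}(G_1,T_{\cO})$ is surjective, and the proof in \cite{O1} rests on the quantum version of this fact. By the Main Theorem the image of this map is always $k[\oO]$. So it is surjective exactly when $\oO$ is normal. Let $G=Sp_8$ and $p>8$, and let $\cO$ be the orbit of Jordan type $(3,3,1,1)$. Then $\oO$ is not normal, see \cite{KP, XS}. Thus the cohomology of $T_{\cO}$ lives in even degrees and has a reduced support, but it is not a cyclic $k[\cN]$-module.

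\begin{thebibliography}{AHR2}
\bibitem[AE]{AE} I.~Aberbach, F.~Enescu, {\em The structure of $F$-pure rings}, Math. Z. 250 (2005).
\bibitem[AH1]{AH1} P.~Achar, W.~Hardesty, {\em Co-$t$-structures on derived categories of coherent sheaves and the cohomology of tilting modules}, Represent. Theory 28 (2024).
\bibitem[AH2]{AH2} P.~Achar, W.~Hardesty, {\em Silting complexes of coherent sheaves and the Humphreys conjecture}, Duke Math. J. 173 (2024); arXiv:2106.04268.
\bibitem[AHR1]{AHR1} P.~Achar, W.~Hardesty, S.~Riche, {\em On the Humphreys conjecture on support varieties of tilting modules}, Transform. Groups 24 (2019).
\bibitem[AHR2]{AHR2} P.~Achar, W.~Hardesty, S.~Riche, {\em Conjectures on tilting modules and antispherical $p$-cells}, arXiv:1812.09960.
\bibitem[AR]{AR} P.~Achar, S.~Riche, {\em Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).
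\bibitem[AI]{AI} T.~Aihara, O.~Iyama, {\em Silting mutation in triangulated categories}, J. London Math. Soc. 85 (2012).
\bibitem[AMM]{AMM} A.~Alekseev, A.~Malkin, E.~Meinrenken, {\em Lie group valued moment maps}, J. Differential Geom. 48 (1998).
\bibitem[AJ]{AJ} H.~H.~Andersen, J.~C.~Jantzen, {\em Cohomology of induced representations for algebraic groups}, Math. Ann. 269 (1984).
\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, V.~Ginzburg, {\em Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).
\bibitem[Be]{Be} R.~Bezrukavnikov, {\em Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).
\bibitem[Boa]{Boa} P.~Boalch, {\em Quasi-Hamiltonian geometry of meromorphic connections}, Duke Math. J. 139 (2007).
\bibitem[Bon]{Bon} M.~Bondarko, {\em Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).
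\bibitem[BD]{BD} J.-L.~Brylinski, P.~Deligne, {\em Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).
\bibitem[FG]{FG} V.~Fock, A.~Goncharov, {\em Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
\bibitem[FP]{FP} E.~Friedlander, B.~Parshall, {\em Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. 108 (1986).
\bibitem[Gr]{Gr} J.~Gruber, {\em Tensor ideals for quantum groups via minimal tilting complexes}, arXiv:2211.10037.
\bibitem[Ha]{Ha} W.~Hardesty, {\em On support varieties and the Humphreys conjecture in type $A$}, Adv. Math. 329 (2018).
\bibitem[Hi]{Hi} V.~Hinich, {\em On the singularities of nilpotent orbits}, Israel J. Math. 73 (1991).
\bibitem[HH]{HH} M.~Hochster, C.~Huneke, {\em Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France 38 (1989).
\bibitem[Hu]{Hu} J.~Humphreys, {\em Comparing modular representations of semisimple groups and their Lie algebras}, in: Modular interfaces, AMS, 1997.
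\bibitem[J1]{J1} J.~C.~Jantzen, {\em Representations of algebraic groups}, 2nd ed., AMS, 2003.
\bibitem[J2]{J2} J.~C.~Jantzen, {\em Nilpotent orbits in representation theory}, in: Lie theory, Progr. Math. 228, 2004.
\bibitem[JPS]{JPS} J.~Jeffries, V.~Pandey, A.~K.~Singh, {\em The variety of nilpotent matrices is $F$-regular}, arXiv:2607.13787.
\bibitem[Ko]{Ko} B.~Kostant, {\em Eigenvalues of a Laplacian and commutative Lie subalgebras}, Topology 3, suppl. 2 (1965).
\bibitem[KP]{KP} H.~Kraft, C.~Procesi, {\em On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982).
\bibitem[KLT]{KLT} S.~Kumar, N.~Lauritzen, J.~F.~Thomsen, {\em Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. 136 (1999).
\bibitem[LT]{LT} R.~Lawther, D.~Testerman, {\em Centres of centralizers of unipotent elements in simple algebraic groups}, Mem. Amer. Math. Soc. 210 (2011).
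\bibitem[MK]{MK} V.~Mehta, W.~van der Kallen, {\em A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices}, Compositio Math. 84 (1992).
\bibitem[O1]{O1} V.~Ostrik, {\em Cohomology of subregular tilting modules for small quantum groups}, arXiv:math/9902094.
\bibitem[O2]{O2} V.~Ostrik, {\em On the equivariant $K$-theory of the nilpotent cone}, Represent. Theory 4 (2000).
\bibitem[Pa]{Pa} D.~Panyushev, {\em Rationality of singularities and the Gorenstein property of nilpotent orbits}, Funct. Anal. Appl. 25 (1991).
\bibitem[Pr]{Pr} A.~Premet, {\em Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra 260 (2003).
\bibitem[SSW]{SSW} S.~Sam, A.~Snowden, J.~Weyman, {\em Homology of Littlewood complexes}, Selecta Math. 19 (2013).
\bibitem[St]{St} R.~Steinberg, {\em Lectures on Chevalley groups}, Yale University, 1968.
\bibitem[XS]{XS} H.~Xiao, B.~Shu, {\em Normality of orthogonal and symplectic nilpotent orbit closures in positive characteristic}, arXiv:1501.00249.
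\end{thebibliography}

\end{document}
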